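\documentclass[oneside,english]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\allowdisplaybreaks[4]
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\aq}{\mathbb{A}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\spp}{\mathrm{Sp}}
\newcommand{\gll}{\mathrm{GL}}
\newcommand{\sll}{\mathrm{SL}}
\newcommand{\sym}{\mathrm{Sym}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\abs}{|\cdot|}
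\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fF}{\mathfrak{F}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bbf}{\mathbf{f}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bpi}{\boldsymbol{\pi}}

\keywords{Miyawaki lifts, central L-values, Eisenstein congruences}
\subjclass{Primary 11F67; Secondary 11F46, 11F33}

\begin{document}
\title{On the nonvanishing of almost all Miyawaki lifts of equal rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ikeda's conjecture predicts that a Miyawaki lift from degree $r$ to degree $r$ is nonzero exactly when a central L-value of degree $4r+2$ is nonzero. Fix $r$ and a weight $\kappa\geq2r+2$. We show that, for every large $N$, there is a single newform of level at most $(\log N)^{2+\varepsilon}$ for which both the lifts and the central values are nonzero for almost all tempered Siegel cusp forms of level $N$.
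\end{abstract}

\maketitle

\section{Introduction}

Let $r,k\in\zz_{>0}$ and put $\kappa=k+r$. Let $\bbf$ be a newform of weight $2k$ with trivial character, $\sigma$ the associated cusp representation of $\mathrm{PGL}_2(\aq)$, and $\bF$ an Ikeda lift of $\bbf$ of degree $2r$ and weight $\kappa$ in the sense of \cite{IY}. Write $\bF|(Z,W)=\bF(\mathrm{diag}(Z,W))$ for the pullback of $\bF$ to the product of two Siegel upper half spaces of degree $r$. For a cusp form $\bg$ of degree $r$ and weight $\kappa$, the Petersson inner product
\[
\bF_{\bg}(Z)=\langle\bF|(Z,-),\bg\rangle
\]
is again such a cusp form. This is the Miyawaki lift of equal rank. It is the case $n=0$ of the lifting from degree $r$ to degree $2n+r$ defined in \cite{Ik}.

The basic problem is to decide whether the lift vanishes. Ikeda \cite{Ik} proposed a formula for its norm, and Ito \cite{It} recast that formula as an identity of refined Gan--Gross--Prasad type. The essential factor in it is $L(n+1/2,\pi\times\sigma)$, where $\pi$ is the cusp representation of $\spp_{2r}(\aq)$ generated by $\bg$. If $\pi$ is tempered and $n>0$, this factor is a convergent Euler product. For $n=0$ the prediction is as follows.

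\begin{conjecture}[{\cite[Conjecture 5.1]{Ik}, \cite{At}}]\label{conj}
The Miyawaki lift of equal rank of $\pi$ is nonzero if and only if $L(1/2,\pi\times\sigma)\neq0$.
\end{conjecture}

This is known for $r=1$ (\cite{Ic}, \cite{At}). For general $r$, Atobe \cite{At} deduced it for tempered parameters from the Gan--Gross--Prasad conjecture and a further hypothesis. See \cite{KY} for other nonvanishing results.

Even a proof of Conjecture \ref{conj} would leave the problem open, because it replaces one nonvanishing question by another. Moment methods give a positive proportion of nonzero central values for $\gll_2\times\gll_2$ \cite{KMV}. They also give nonvanishing results for $\gll_3\times\gll_2$ \cite{Kh}, for $\gll_4\times\gll_2$ \cite{BLM}, and for Siegel modular forms of degree two \cite{BD}. In general degree, the average order of vanishing of the standard L-function is bounded under the generalized Riemann hypothesis \cite{KWY}. To our knowledge, no result of positive proportion is known for $L(1/2,\pi\times\sigma)$ when $r\geq2$.

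In this paper we prove nonvanishing for almost all $\pi$, in every degree. Let $\cS(N)$ be the space of cusp forms of degree $r$ and weight $\kappa$ for the principal congruence subgroup of level $N$, and let $d(N)$ be its dimension. Decompose
\[
\cS(N)=\bigoplus_{\pi}\cS(N)_{\pi}
\]
according to the isomorphism classes of cusp representations of $\spp_{2r}(\aq)$.

\begin{thm}\label{thm:intro}
Let $r\geq1$, $\kappa\geq2r+2$ and $\varepsilon>0$. For every sufficiently large $N$, there are a newform $\bbf$ of weight $2k$, trivial character and level at most $(\log N)^{2+\varepsilon}$, and an Ikeda lift $\bF$ of $\bbf$, with the following properties.
\begin{enumerate}
\item The Miyawaki lifting $\bg\mapsto\bF_{\bg}$ maps $\cS(N)$ to itself, and its kernel has dimension at most $\varepsilon d(N)$.
\item We have
\[
\sum_{\substack{\pi\ \mathrm{tempered}\\ L(1/2,\pi\times\sigma)=0}}\dim\cS(N)_{\pi}\leq\varepsilon d(N).
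\]
\end{enumerate}
\end{thm}

Here $L(s,\pi\times\sigma)$ is the partial L-function. For tempered $\pi$, its order at $1/2$ does not depend on the omitted places.

\begin{rem}
The theorem is unconditional. Granting Arthur's classification, the nontempered $\pi$ account for only $o(d(N))$ dimensions (Remark \ref{rem:tempered}), so that the word ``tempered'' can then be removed. The form $\bbf$ is the same for all $\pi$, but it depends on $N$. Our method does not treat a fixed $\bbf$, and it does not give the formula for the norms.
\end{rem}

The proof uses no moments. The pullback of a Siegel Eisenstein series is nondegenerate on $\cS(N)$, since its eigenvalues are convergent Euler products. A maximal minor of its Fourier coefficients has logarithmic height $O(d(N)\log N)$. Hence the pullback keeps almost all of its rank modulo all but $O(\log N)$ primes. For a suitable small prime $p$, we construct an Ikeda lift congruent to the Eisenstein series modulo $p$, by raising the level at a second small prime $\ell$. This multiplies the pullback by an Euler factor at $\ell$, and we control its rank modulo $p$ by a second determinant.

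The use of Eisenstein congruences for central values on $\gll_2$ goes back to Mazur \cite{Ma}; see also \cite{Va} and \cite{Ko}. Congruences between Saito--Kurokawa lifts and Siegel Eisenstein series were studied by Yamauchi \cite{Ya}. Our passage from lifts to L-values combines the tower argument of Rallis \cite{Ra} with the use of residual representations, as in \cite{GJR}.

The plan of the paper is the following. In \S\ref{sec:reduction} we show that a nonzero lift forces a nonzero central value. In \S\ref{sec:main} we state the main theorem, a lower bound for the rank of $\bF|$, and deduce Theorem \ref{thm:intro}. The main theorem is proved in \S\ref{sec:proof}.

\section*{Notations}

We fix $r$ and $\kappa\geq2r+2$, so that $k\geq r+2$. Implied constants may depend on them. Put $e(x)=\exp(2\bpi ix)$, and let $\psi$ be the character of $\aq/\qq$ with $\psi_\infty=e$. For $t\in\qq^\times$, let $\chi_t$ be the Hecke character attached to $\qq(\sqrt t)$. Unless otherwise stated, $v$ denotes a prime. For a Hecke character $\chi$, we put $\chi(v)=\chi_v(v)$ if $\chi_v$ is unramified and $\chi(v)=0$ otherwise. The Euler product over the primes not dividing $M$ is written $L^{(M)}(s,\chi)$.

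Put $G=\spp_{2r}$ and $H=\spp_{4r}$, and let $\iota:G\times G\to H$ be the block diagonal embedding. Let $K(N)=\prod_vK_v(N)\subset G(\widehat{\zz})$ be the principal congruence subgroup. Let $\cM(N)\supset\cS(N)$ be the space of all modular forms of degree $r$, weight $\kappa$ and level $N$, and let $\pr_N$ be the average over $K(N)$. The rank of an element of $\cM(N)\otimes\cM(N)$ means its rank as a tensor.

In $\spp_{2d}$ we denote by $P$ the Siegel parabolic subgroup, and put
\[
n(b)=\begin{pmatrix}1_d&b\\&1_d\end{pmatrix},\qquad w=\begin{pmatrix}&1_d\\-1_d&\end{pmatrix}.
\]
Let $\mu$ be a character of $\qq_v^\times$. For even $d$, let $I_d(\mu)$ be the representation of $\spp_{2d}(\qq_v)$ obtained from $\mu\circ\det$ by normalized induction. Let $I_1(\mu)$ be the genuine principal series of the double cover of $\sll_2(\qq_v)$ which is called $I_1^{\psi}(\mu\chi_{-1}^r)$ in \cite{IY}.

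Let $d\in\{1,2r\}$, let $B\in\sym_d(\qq)$ be nondegenerate, and put $\chi^B=\chi_{(-1)^r\det B}$. The Jacquet integral
\[
J_B(\phi)=\int_{\sym_d(\qq_v)}\phi(wn(b))\psi_v(-\tr Bb)\,db,\qquad \mathrm{vol}(\sym_d(\zz_v))=1,
\]
spans the space of functionals on $I_d(\mu)$ on which $n(b)$ acts by $\psi_v(\tr Bb)$. Put
\[
b_1(\mu)=L(1,\mu^2),\qquad b_{2r}(\mu)=L(r+1/2,\mu)\prod_{j=1}^rL(2j-1,\mu^2).
\]
If $v$ is odd, $\mu$ is unramified, and $\phi^\circ$ is the normalized spherical vector, then
\[
J_B(\phi^\circ)=b_d(\mu)^{-1}L(1/2,\mu\chi^B_v)\,\fF_v(B,\mu(v)).
\]
Here $\fF_v(B,Y)=0$ unless $B$ is $v$-integral. If $B$ is $v$-integral, then $\fF_v(B,Y)$ is a polynomial in $v^{-r-1/2}Y$ with integer coefficients and constant term $1$, and
\[
\fF_v(B,Y)=Y^{2f_v(B)}\fF_v(B,Y^{-1}),\qquad f_v(B)=\lfloor\tfrac12\ord_v\det B\rfloor.
\]
For $d=2r$, this is the functional equation of the Siegel series \cite{Ka}. It follows that
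\[
G_{v,B}(\lambda):=v^{(2k-1)f_v(B)}\fF_v(B,\lambda v^{1/2-k})=\lambda^{2f_v(B)}\fF_v(B,\lambda^{-1}v^{k-1/2})\in\zz[\lambda,\lambda^{-1}].
\]

When an isomorphism $\cc\simeq\overline{\qq}_p$ is given, $\cO$ denotes the valuation ring and $\fm$ its maximal ideal. A modular form is called integral if its Fourier coefficients lie in $\cO$. Let $N\geq3$ and $p\nmid N$. By the $q$-expansion principle \cite[Chapter V]{FC}, the integral forms in $\cM(N)$ form a lattice defined over $\zz_p[\zeta_N]$. It is stable under $G(\zz/N\zz)$ and the Hecke operators at the primes not dividing $Np$. Ranks modulo $\fm$ refer to this lattice.

\section{Reduction to the rank of a pullback}\label{sec:reduction}

First we recall the Ikeda lifting with level. The following is the theorem of Ikeda and Yamana, applied to $\sigma\otimes\chi_{-1}^r$.

\begin{thm}[{\cite[Theorems 1.1 and 1.2]{IY}}]\label{thm:IY}
Let $\sigma$ be a cusp representation of $\mathrm{PGL}_2(\aq)$ of weight $2k$. Assume that each $\sigma_v$ is the unique irreducible subrepresentation of a principal series $\mu_v\times\mu_v^{-1}$, and that $\prod_v\mu_v(-1)=(-1)^\kappa$. Let $A_d(\mu_v)$ be the unique irreducible subrepresentation of $I_d(\mu_v)$. Then there is a function $c$ on $\qq_{>0}$ such that, for both $d=1$ and $d=2r$,
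\[
\otimes_v\phi_v\longmapsto\sum_{B>0}c(\det B)\prod_v\frac{b_d(\mu_v)J_B(\phi_v)}{L(1/2,\mu_v\chi^B_v)}\;e(\tr BZ)
\]
is an equivariant embedding of $\otimes_vA_d(\mu_v)$ in the space of cusp forms of degree $d$ and weight $k+d/2$.
\end{thm}

The forms in the image for $d=2r$ are called Ikeda lifts. They generate an irreducible cusp representation $\Sigma$ of $H(\aq)$.

\begin{thm}\label{thm:tower}
Let $\pi$ and $\pi'$ be cusp representations of $G(\aq)$, with $\pi$ tempered. Assume that
\[
\int_{(G(\qq)\backslash G(\aq))^2}\varphi(\iota(x,y))\overline{g(x)g'(y)}\,dx\,dy\neq0
\]
for some $\varphi\in\Sigma$, $g\in\pi$ and $g'\in\pi'$. Then $L(s,\pi\times\sigma)$ does not vanish at $s=1/2$.
\end{thm}

We need a local lemma. Let $V=X\oplus V^0\oplus X^*$ be a symplectic space over $\qq_v$ of dimension $2d$, with $d$ even, where $X$ and $X^*$ are isotropic and in duality. Let $U_X$ be the unipotent radical of the stabilizer of $X$. It has the quotient $X\otimes V^0$, so each $\xi\in\mathrm{Hom}(X,V^0)$ defines a character $\psi_\xi:x\otimes u\mapsto\psi_v(\langle\xi x,u\rangle)$ of $U_X$.

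\begin{lem}\label{lem:jacquet}
Put $Y=\xi(X)$. The twisted Jacquet module $I_d(\mu)_{U_X,\psi_\xi}$ is zero unless $Y$ is isotropic. If $Y$ is isotropic, the unipotent radical of its stabilizer in $\spp(V^0)$ acts trivially on this module.
\end{lem}

\begin{proof}
Regard $I_d(\mu)$ as a space of sections over the set of Lagrangians $\Lambda$, and filter it by $\dim(\Lambda\cap X)$. Each $U_X$-orbit contains a unique Lagrangian $X_0\oplus\Lambda^0\oplus(X_0^\perp\cap X^*)$ with $X_0\subset X$ and $\Lambda^0\subset V^0$. The image of its stabilizer in $X\otimes V^0$ contains $X\otimes\Lambda^0$. So the orbit carries nonzero $\psi_\xi$-coinvariants only if $Y\subset\Lambda^0$.

The graded pieces of the twisted Jacquet module are therefore spaces of sections of line bundles over sets of pairs $(X_0,\Lambda^0)$ with $Y\subset\Lambda^0$. The unipotent radical in question fixes these pairs and acts trivially on the fibers. Since it is a union of compact subgroups, it acts trivially on the whole module.
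\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:tower}]
Let $\rho$ be a cusp representation of a symplectic group. The global intertwining operator on the induced representation $\sigma\abs^s\rtimes\rho$ has the form
\begin{equation}\label{eq:const}
\bM(s)=\frac{L^S(s,\rho\times\sigma)\zeta^S(2s)}{L^S(s+1,\rho\times\sigma)\zeta^S(2s+1)}\bigotimes_{v\in S}\bM_v(s)
\end{equation}
on the vectors which are unramified outside a large finite set $S$ of places.

First take $\rho=\Sigma$. We have
\[
L^S(s,\Sigma\times\sigma)=L^S(s,\sigma)\prod_{i=1}^{2r}L^S(s+r+\tfrac12-i,\sigma\times\sigma),
\]
so the quotient in (\ref{eq:const}) has a pole at $s=r+1/2$. A local intertwining operator never vanishes identically at a point. Hence the Eisenstein series has a pole there, and its residues are square-integrable. Let $\Sigma^+$ be an irreducible constituent, unramified outside $S$, of the representation of $\spp_{4r+4}(\aq)$ which they generate. It has the following properties.
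\begin{itemize}
\item Among the proper standard parabolic subgroups, only the one with Levi subgroup $\gll_2\times H$ gives a nonzero constant term. Restricted to the Levi subgroup, this constant term maps $\Sigma^+$ onto $\sigma|\det|^{r+1}\boxtimes\Sigma$. Here $r+1=(2r+\frac32)-(r+\frac12)$ includes the modulus character.
\item For $v\notin S$, we have $\Sigma_v^+\simeq I_{2r+2}(\mu_v)$. Indeed, the Satake parameters agree, and the right hand side is irreducible because $\mu_v$ is unitary \cite{KR}.
\end{itemize}

Write the underlying symplectic space as $V_1\oplus V_2$, where $\dim V_1=2r+4$ and $\spp(V_2)=G$. For $\varphi^+\in\Sigma^+$, put
\[
\Theta(h)=\int_{G(\qq)\backslash G(\aq)}\varphi^+(h,y)\overline{g'(y)}\,dy,\qquad h\in\spp(V_1)(\aq).
\]
This function has uniform moderate growth. Let $X\subset V_1$ be isotropic. Fourier expansion along $X\otimes V_2$ shows that the constant term of $\Theta$ along the stabilizer of $X$ is
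\[
\int_{G(\qq)\backslash G(\aq)}\sum_{\xi\in\mathrm{Hom}(X,V_2)}\varphi^+_\xi(h,y)\overline{g'(y)}\,dy,
\]
where $\varphi^+_\xi$ is the $(U_X,\psi_\xi)$-coefficient. The sum converges absolutely, with moderate growth in $y$.

Apply Lemma \ref{lem:jacquet} at one prime $v\notin S$. It shows that $\varphi_\xi^+=0$ unless $Y=\xi(X)$ is isotropic. In that case $\varphi^+_\xi$ is left invariant under $U(\qq_v)$, where $U\subset G$ is the unipotent radical of the stabilizer of $Y$. It is also left invariant under $U(\qq)$, and hence under $U(\aq)$ by strong approximation. We group the terms according to $Y$ and unfold the sum over each $G(\qq)$-orbit of subspaces. As $g'$ is cuspidal, only $\xi=0$ contributes.

Consequently, the only nonzero proper constant term of $\Theta$ is the one along the parabolic subgroup $Q$ with Levi subgroup $\gll_2\times G$. On that Levi subgroup it is a finite sum of functions
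\[
(a,x)\mapsto\delta_Q^{1/2}(a)|\det a|^{-1/2}\phi(a)\int_{G(\qq)\backslash G(\aq)}\varphi(\iota(x,y))\overline{g'(y)}\,dy,\qquad\phi\in\sigma,\ \varphi\in\Sigma,
\]
since $\delta_Q^{1/2}(a)=|\det a|^{r+3/2}$. Every such function occurs for some $\varphi^+$. The exponent $-1/2$ is negative, and $\Theta-\Theta_Q$ is rapidly decreasing on a Siegel set \cite[I.2.12]{MW}. Thus $\Theta$ is square-integrable, and so are its derivatives, which are functions of the same kind.

The inner product of $\Theta$ with the pseudo-Eisenstein series attached to a Paley--Wiener section $\Phi(s)$ of $\sigma\abs^s\rtimes\pi$ is the pairing of $\Theta_Q$ with $\Phi(1/2)$. By assumption, it is nonzero for suitable $\varphi^+$ and $\Phi$. Hence the projection of $\Theta$ to the part of the $L^2$-space with cuspidal support $\sigma\boxtimes\pi$ is nonzero. The same formula shows that the Casimir operator acts on this projection by the eigenvalue belonging to $s=1/2$. By Langlands' spectral decomposition \cite{MW}, the operator (\ref{eq:const}) for $\rho=\pi$ has a pole at $s=1/2$.

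Since $\pi$ and $\sigma$ are tempered, the operators $\bM_v(s)$ are holomorphic for $\mathrm{Re}(s)>0$, and the denominator in (\ref{eq:const}) is finite and nonzero at $s=1/2$. The pole of $\zeta^S(2s)$ is simple. Therefore $L^S(s,\pi\times\sigma)$ has no zero at $s=1/2$.
\end{proof}

\section{Statement of the main theorem}\label{sec:main}

\begin{thm}\label{thm:main}
Let $0<\varepsilon<1$. There is a prime $q=q(r,\kappa,\varepsilon)$ such that the following holds for all sufficiently large $N$. There exist a prime $\ell$ with $\ell q^2\leq(\log N)^{2+\varepsilon}$, a newform $\bbf\in S_{2k}(\Gamma_0(\ell q^2))$, and an Ikeda lift $\bF$ of $\bbf$ such that
\[
\bF|\in\cS(N)\otimes\cS(N),\qquad\rank\bF|\geq(1-\varepsilon)d(N).
\]
\end{thm}

This implies Theorem \ref{thm:intro}. Indeed, both the left and the right kernel of $\bF|$ have dimension at most $\varepsilon d(N)$. The right kernel is the kernel of the Miyawaki lifting. By Theorem \ref{thm:tower}, the left kernel contains $\cS(N)_\pi$ whenever $\pi$ is tempered and $L(1/2,\pi\times\sigma)=0$.

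We will use the following special case of an equidistribution theorem of Kim, Wakatsuki and Yamauchi. Let $t_{\pi,\ell}\in\mathrm{SO}_{2r+1}(\cc)$ be the Satake parameter of $\pi_\ell$, and let $m_\ell$ be the spherical Plancherel measure. By Macdonald's formula, the density of $m_\ell$ on the compact torus is bounded independently of $\ell$.

\begin{thm}[{\cite[Theorem 1.1 and \S1]{KWY}}]\label{thm:KWY}
We have $d(N)\asymp N^{2r^2+r}$. For a fixed polynomial class function $R$ on $\mathrm{SO}_{2r+1}(\cc)$, we have
\[
d(N)^{-1}\sum_\pi\dim\cS(N)_\pi\,R(t_{\pi,\ell})=\int R\,dm_\ell+o(1)\qquad(N\to\infty),
\]
uniformly for primes $\ell\nmid N$ with $\ell\leq(\log N)^3$.
\end{thm}

\begin{rem}\label{rem:tempered}
Grant Arthur's classification \cite{Ar}. If the global parameter of $\pi$ is generic, then its constituents are self-dual and, up to a twist, regular algebraic. In this case $\pi$ is tempered by \cite{Car}. Otherwise $t_{\pi,\ell}$ has an eigenvalue of absolute value at least $\ell^{1/2}$ for every $\ell\nmid N$. The function $R(t)=\sum_{j=1}^{2r+1}\tr(t^j)^2$ is nonnegative on unitary representations, and Newton's identities give $R(t_{\pi,\ell})\gg\ell$ for such $\pi$. Theorem \ref{thm:KWY}, with $\ell>\log N$, now shows that the nontempered $\pi$ contribute $o(d(N))$ to $d(N)$. This remark is not used below.
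\end{rem}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Until \S\ref{sub:primes}, we fix an odd prime $q$ and a Hecke character $\omega$ of finite order and conductor $q$ such that $\omega^2\neq1$ and $\omega_\infty=\mathrm{sgn}^\kappa$. Implied constants, and the meaning of ``large $p$'', may depend on $\omega$. They never depend on $N$ or $\ell$. Put $\mu^0=\omega\abs^{k-1/2}$.

For a prime $\ell$, let $P_\ell(X)$ be the polynomial over the spherical Hecke algebra of $G(\qq_\ell)$ whose Satake transform is $t\mapsto\det(1-Xt)$. Its coefficients are $\zz[1/\ell]$-linear combinations of double cosets.

\subsection{Eisenstein series}\label{sub:eis}

Let $M$ be a multiple of $2q$. Let $\mu=(\mu_v)_v$ be a family of characters such that $\mu_q$ has conductor $q$ and the others are unramified. Put $b_0=\left(\begin{smallmatrix}&1_r\\1_r&\end{smallmatrix}\right)$. Define $\phi_M(\mu)=\otimes_v\phi_v\in\otimes_vI_{2r}(\mu_v)$ as follows.
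\begin{itemize}
\item If $v\nmid M$, then $\phi_v=\phi^\circ$.
\item If $v\mid M$, then $\phi_v$ is supported on $P(\qq_v)wn(b_0+M\sym_{2r}(\zz_v))$ and equals $1$ on $wn(b_0+M\sym_{2r}(\zz_v))$.
\end{itemize}
This vector is invariant under the principal congruence subgroup of level $M$.

The point $Pwn(b_0)$ of $P\backslash H$ is the graph of the anti-symplectic map $b_0$. Its $\iota(G\times G)$-orbit is open and dense, and its stabilizer is $\{\iota(u,u^\natural)\}$, where $u^\natural=b_0ub_0$. So a local section $\phi$ is determined by the function
\[
\Xi_\phi(u)=\phi(wn(b_0)\iota(u,1))
\]
on $G(\qq_v)$, and the two factors of $G\times G$ act on $\Xi_\phi$ by right and left translation. For $v\mid M$, the function $\Xi_{\phi_v}$ is the characteristic function of $K_v(M)$. In particular,
\begin{equation}\label{eq:block}
(\pr_N\otimes1)\phi_M(\mu)=(1\otimes\pr_N)\phi_M(\mu)\qquad\text{if }N\mid M.
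\end{equation}

Since $\kappa>2r+1$, the holomorphic Eisenstein series $E(\phi_M(\mu^0))$ of weight $\kappa$ converges absolutely. Only the big cell contributes to its Fourier expansion. Put
\[
C^0_M(t)=\bpi^{-k}t^{k-1/2}L^{(M)}(k,\omega\chi_{(-1)^rt}),\qquad t\in\qq_{>0}.
\]
For a suitable constant $c_\infty\neq0$ independent of $M$, the form
\[
\bE_M=c_\infty M^{r(2r+1)}\prod_{v\nmid M}b_{2r}(\mu_v^0)\cdot E(\phi_M(\mu^0))
\]
has the Fourier coefficients
\begin{align}
a_M(B)&=C_M^0(\det B)\,e(\tr Bb_0)\prod_{v\nmid M}\fF_v(B,\omega(v)v^{1/2-k})\nonumber\\
&=C^0_M(n)\,x_M^{2k-1}\,e(\tr Bb_0)\prod_{v\nmid M}G_{v,B}(\omega(v)).\label{eq:coef}
\end{align}
Here $B$ runs over the positive definite matrices such that $MB$ is half-integral. We have written $\det B=nx^2$ with a squarefree integer $n$ and $x\in\qq_{>0}$, and $x_M=\prod_{v\mid M}v^{\ord_vx}$.

\begin{lem}\label{lem:eis}
\begin{enumerate}
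\item There are $a,C\in\zz_{>0}$, independent of $M$ and $B$, such that $aM^Ca_M(B)$ is an integer of $\qq(\omega,\zeta_{2M})$. All conjugates of $a_M(B)$ are $O(\det B^{k-1/2})$.
\item If $0\neq\bg\in\cS(M)$, then $\langle\bE_M|(-,W),\bg\rangle$ is not identically zero.
\item Let $N\mid M$, and let $\ell\nmid M$ be a prime. Then
\[
(\pr_N\otimes1)\bE_{M\ell}|=\frac{\ell^{r(2r+1)}}{\#G(\ff_\ell)}\,\bigl(P_\ell(\omega(\ell)\ell^{-k})\pr_N\otimes1\bigr)\bE_M|.
\]
\end{enumerate}
\end{lem}

\begin{proof}
(1) The character $\chi=\omega\chi_{(-1)^rn}$ has parity $(-1)^k$. Its conductor $\mathfrak{c}$ is divisible by $q$, and $\mathfrak{c}/n$ divides $4q$. By the functional equation, $C^0_M(n)$ is a fixed element of $\qq(i)$ times
\[
(n/\mathfrak{c})^k\,\frac{\tau(\chi)}{\sqrt n}\,L(1-k,\overline\chi)\prod_{v\mid M}(1-\chi(v)v^{-k}).
\]
Factor the Gauss sum $\tau(\chi)$ into its $q$-part and a quadratic Gauss sum. This shows that $\tau(\chi)/\sqrt n$ lies in a finite subset of $\qq(\omega,\zeta_{4q})$. By \cite{Cz}, $L(1-k,\overline\chi)$ is an algebraic integer unless $\mathfrak{c}$ is a prime power, which excludes only finitely many $\chi$. Since $(2M)^rx\in\zz$, the first assertion follows from (\ref{eq:coef}).

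A conjugate of $a_M(B)$ has the absolute value of the same expression formed with a conjugate of $\omega$. The Euler products in it are bounded, because $\prod_v\int|\phi^\circ(wn(b))|\,db$ converges for $\kappa>2r+1$.

(2) Let $g$ be the adelization of $\bg$, and let $\Xi$ be the product of the functions $\Xi_{\phi_v}$ over all places. The basic identity of the doubling method \cite{GPSR} gives
\[
\int_{G(\qq)\backslash G(\aq)}E(\phi_M(\mu^0))(\iota(x,y^\natural))\overline{g(x)}\,dx=\int_{G(\aq)}\Xi(u)\overline{g(yu)}\,du.
\]
At infinity, $\Xi$ is a nonzero multiple of the lowest weight matrix coefficient of $\pi_\infty$, so it acts on $\overline g$ by a nonzero scalar. At $v\mid M$, it acts by a volume. The remaining primes act on the $\pi$-component by
\begin{equation}\label{eq:unr}
\prod_{v\nmid M}b_{2r}(\mu_v^0)^{-1}\det(1-\omega(v)v^{-k}t_{\pi,v})^{-1}.
\end{equation}
The eigenvalues of $t_{\pi,v}$ have absolute value at most $v^r$, and $k>r+1$. Hence this product is nonzero.

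(3) The unramified computation (\ref{eq:unr}) is equivalent to the identity
\[
\Xi_{\phi^\circ}*P_\ell(\omega(\ell)\ell^{-k})=b_{2r}(\mu_\ell^0)^{-1}1_{G(\zz_\ell)}
\]
of functions on $G(\qq_\ell)$; see \cite{Bo}. The average of $1_{K_\ell(\ell)}$ over $G(\zz_\ell)$ is $\#G(\ff_\ell)^{-1}1_{G(\zz_\ell)}$. Since $\Xi_\phi$ determines $\phi$, the asserted identity already holds for the sections.
\end{proof}

Put $\cK_N=(\pr_N\otimes1)\bE_{2qN}|$. By (\ref{eq:block}), it lies in $\cM(N)\otimes\cM(N)$. We note that
\begin{equation}\label{eq:noncusp}
\dim\cM(N)-d(N)\ll N^{2r^2-r+1}=o(d(N)).
\end{equation}
This follows by induction on $r$, since there are at most $N^{2r}$ boundary components of degree $r-1$, and each contributes $O(N^{2(r-1)^2+r-1})$ dimensions.

\begin{prop}\label{prop:height}
Let $\delta>0$ and $N\geq3$. There is a set of $O_\delta(\log N)$ rational primes, containing the divisors of $2qN$, with the following property. If $p$ is outside this set and $\fp\mid p$ is a prime of $\qq(\omega)$, then there is an isomorphism $\cc\simeq\overline{\qq}_p$ inducing $\fp$ for which $\cK_N$ is integral and
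\[
\rank(\cK_N\bmod\fm)\geq(1-\delta)d(N).
\]
\end{prop}

\begin{proof}
Put $M=2qN$ and $\rho=\rank\bE_M|$. Then $\rho\leq\dim\cM(M)\ll d(N)$. A form in $\cM(M)$ is determined by its Fourier coefficients at the indices $T$ with $\tr T\leq M^{O(1)}$. To see this, apply Siegel's bound for level one to the product of its translates under $G(\zz/M\zz)$. Hence the matrix of Fourier coefficients
\[
A(T_1,T_2)=\sum_Ra_M\begin{pmatrix}T_1&R\\{}^tR&T_2\end{pmatrix}
\]
of $\bE_M|$ has a nonzero $\rho\times\rho$ minor in which all $\tr T_i\leq M^{O(1)}$. Multiply its entries by $aM^C$, and call the resulting determinant $\Delta$. By Lemma \ref{lem:eis} (1), $\Delta$ is an integer of $\qq(\omega,\zeta_{2M})$, and all its conjugates are bounded by
\[
\rho!\,M^{O(\rho)}=\exp(O(d(N)\log N)).
\]

Exclude the primes dividing $aM\cdot\#G(\zz/2q\zz)$. For a prime $\fp$ of $\qq(\omega)$ above any other $p$, let $c(\fp)$ be the minimum of $\ord_{\mathfrak{P}}\Delta$ over the primes $\mathfrak{P}\mid\fp$ of $\qq(\omega,\zeta_{2M})$. These primes are unramified, so $\prod_\fp\fp^{c(\fp)}$ divides $\Delta$. Taking norms, we get
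\[
\sum_\fp c(\fp)\log\mathrm{N}\fp\ll d(N)\log N.
\]
Thus $c(\fp)\leq\delta d(N)$ with $O_\delta(\log N)$ exceptions. For a nonexceptional $\fp$, choose the isomorphism so that it induces a prime $\mathfrak{P}$ attaining the minimum. By the theory of elementary divisors, the rank of $\bE_M|$ drops by at most $c(\fp)$ modulo $\fm$.

The idempotent $\pr_N$ preserves the lattice in $\cM(M)$. By (\ref{eq:block}), $\bE_M|$ is block diagonal with respect to it, and $\cK_N$ is one of the two blocks. So the rank of $\cK_N$ also drops by at most $c(\fp)$. Finally, $\rank\cK_N\geq d(N)$ by Lemma \ref{lem:eis} (2).
\end{proof}

\subsection{The Euler factor at $\ell$}

\begin{prop}\label{prop:euler}
There is a constant $C_1$, depending only on $r$ and $\kappa$, with the following property. Let $\delta>0$, let $N$ be large in terms of $\delta$, and let $\ell\leq(\log N)^3$ be a prime not dividing $N$. Then there is a set $\mathcal{B}_\ell$ of primes with
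\[
\sum_{p\in\mathcal{B}_\ell}\log p\leq C_1\delta^{-1}\log\ell
\]
such that, for $p\notin\mathcal{B}_\ell$, $p\nmid N\ell$, and any isomorphism $\cc\simeq\overline{\qq}_p$, the operator $P_\ell(-1)$ on $\cM(N)$ has corank at most $3\delta d(N)$ modulo $\fm$.
\end{prop}

\begin{proof}
The operator $P_\ell(-1)$ is self-adjoint on $\cS(N)$, with eigenvalues $\det(1+t_{\pi,\ell})$. Put
\[
R_j(t)=\bigl(1-2^{-2r-1}\det(1+t)\bigr)^{2j}.
\]
Then $R_j(t_{\pi,\ell})\geq0$ for all $\pi$, and $R_j(t_{\pi,\ell})=1$ if the eigenvalue is zero. On the compact torus we have $0\leq R_j\leq1$, and $R_j\to0$ almost everywhere. So we can fix $j$ such that $\int R_j\,dm_\ell<\delta/2$ for all $\ell$. By Theorem \ref{thm:KWY}, the kernel of $P_\ell(-1)$ on $\cS(N)$ has dimension at most $\delta d(N)$.

Let $\Delta_\ell$ be the product of the nonzero eigenvalues on $\cS(N)$, with multiplicity. The multiset of eigenvalues is stable under $\mathrm{Aut}(\cc)$, by the rationality theory of Siegel modular forms (see \cite[\S\S9--10]{Sh2}). For some $C=C(r,\kappa)$, every eigenvalue is at most $\ell^C$ in absolute value and becomes an algebraic integer after multiplication by $\ell^C$. Hence $\ell^{Cd(N)}\Delta_\ell$ is a nonzero rational integer of absolute value at most $\ell^{2Cd(N)}$. So the set
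\[
\mathcal{B}_\ell=\{p\neq\ell\mid\ord_p\Delta_\ell>\delta d(N)\}
\]
satisfies the required bound with $C_1=2C$.

The lattice of cusp forms is defined over the unramified ring $\zz_p[\zeta_N]$. On its quotient by the kernel, $P_\ell(-1)$ has determinant $\Delta_\ell$. Therefore the corank on $\cS(N)$ modulo $\fm$ is at most $\delta d(N)+\ord_p\Delta_\ell\leq2\delta d(N)$. Now use (\ref{eq:noncusp}).
\end{proof}

\subsection{The Eisenstein congruence}

In this subsection, $p$ is a large prime, an isomorphism $\cc\simeq\overline{\qq}_p$ is fixed, and $\ell\nmid2qp$ is a prime. We assume that $\omega$ takes values in $\zz_p$ and that
\begin{equation}\label{eq:adm}
\ell\equiv1\bmod4,\qquad\ell^2\not\equiv1\bmod p,\qquad\ord_p(\omega(\ell)+\ell^k)=1.
\end{equation}

\begin{prop}\label{prop:cong}
There are a newform $\bbf\in S_{2k}(\Gamma_0(\ell q^2))$, a family $\mu$ as in \S\ref{sub:eis}, and an equivariant map from $\otimes_vI_{2r}(\mu_v)$ to the space of Ikeda lifts of $\bbf$, with the following property. For every multiple $M$ of $2q\ell$ prime to $p$, a scalar multiple $\bF_M$ of the image of $\phi_M(\mu)$ is integral and satisfies $\bF_M\equiv\bE_M\bmod\fm$.
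\end{prop}

Let $\mathcal{F}$ be the set of newforms of weight $2k$ and trivial character which are unramified outside $2q\ell$ and satisfy
\[
a_v(\bbf)\equiv\omega(v)+\omega(v)^{-1}v^{2k-1}\bmod\fm\qquad(v\nmid2q\ell p).
\]
We will see in Lemma \ref{lem:half} that it is not empty. Regard $\omega$ as a Galois character, let $\nu$ be the $p$-adic cyclotomic character, and put $\chi_{\mathrm{I}}=\omega^{-1}\nu^{2k-1}$ and $\chi_{\mathrm{II}}=\omega$. For $\bbf\in\mathcal{F}$, the Galois representation $\rho_{\bbf}$ has semisimplified reduction $\overline\chi_{\mathrm{I}}\oplus\overline\chi_{\mathrm{II}}$.

\begin{lem}\label{lem:local}
Every $\bbf\in\mathcal{F}$ has level $\ell q^2$ and is ordinary at $p$. There are characters $\lambda_v:\qq_v^\times\to\cO^\times$, congruent to $\omega_v$ modulo $\fm$ and equal to it on $\zz_v^\times$, such that $\mu_v=\lambda_v\abs^{k-1/2}$ satisfies the following.
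\begin{itemize}
\item For $v\neq\ell$, we have $\sigma_v=\mu_v\times\mu_v^{-1}$.
\item We have $\mu_\ell(\ell)=-\ell^{1/2}$, and $\sigma_\ell$ is the special subrepresentation of $\mu_\ell^{-1}\times\mu_\ell$.
\end{itemize}
\end{lem}

\begin{proof}
We use local-global compatibility. For $v\in\{2,q,\ell\}$ we have $v^2\not\equiv1\bmod p$. So the inertial type of $\rho_{\bbf}$ at $v$ has order prime to $p$, and it equals that of $\chi_{\mathrm{I}}\oplus\chi_{\mathrm{II}}$. Since $\omega^2\neq1$, $\sigma_q$ is a principal series of conductor $q^2$. If $\sigma_2$ were special, then $\omega(2)^2$ would be congruent to $2^{2k}$ or $2^{2k-2}$, which is false for large $p$.

There are finitely many newforms of level $q^2$, and none of them lies in $\mathcal{F}$ for large $p$. Hence $\sigma_\ell$ is special, with Frobenius eigenvalues $\pm(\ell^k,\ell^{k-1})$. By (\ref{eq:adm}), the sign is $-$.

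If $\bbf$ were not ordinary at $p>2k$, then the reduction of $\rho_{\bbf}$ would be irreducible \cite[Theorem 2.6]{Ed}. So a decomposition group $D_p$ stabilizes a line, on which it acts by a lift of $\overline\chi_{\mathrm{I}}$. It acts on the quotient by an unramified lift of $\overline\chi_{\mathrm{II}}$, and we let $\lambda_p(p)$ be the unit root. For $v\neq p$, we take $\lambda_v$ to be a constituent of the local Galois representation which lifts $\overline\chi_{\mathrm{II}}$.
\end{proof}

The next lemma is what allows us to use a single newform. It is an analogue of \cite[Lemma 4.8]{Ca}. Let $\TT$ be the $\zz_p$-subalgebra of $\prod_{\bbf\in\mathcal{F}}\cO$ generated by the tuples $(a_v(\bbf))_{\bbf}$ for $v\nmid2q\ell p$.

\begin{lem}\label{lem:dvr}
If $\mathcal{F}\neq\emptyset$, then $\TT$ is a discrete valuation ring with residue field $\ff_p$.
\end{lem}

\begin{proof}
Let $\Gamma_1$ and $\Gamma_2$ be the Galois groups of the maximal extensions of $\qq$ unramified outside $2qp\infty$ and $2q\ell p\infty$, respectively. Put $W_j=\ff_p(\omega^{-2}\nu^j)$ and $W=W_{2k-1}$. For $j\geq2$, the group $K_{2j-2}(\zz[\zeta_q,1/2q])$ is finite, by the theorems of Quillen and Borel \cite{Bor}. For large $p$, its $p$-part surjects onto $H^2(\zz[\zeta_q,1/2qp],\zz_p(j))$ \cite{So}. Hence, for large $p$,
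\[
H^2(\Gamma_1,W_{2k-1})=H^2(\Gamma_1,W_{2k})=0.
\]
We deduce two bounds.
\begin{itemize}
\item We have $\dim H^1(\Gamma_2,W)=1$. Indeed, $W$ is odd, so the Euler characteristic formula gives $\dim H^1(\Gamma_1,W)=1$. No class is ramified at $\ell$, because $\mathrm{Frob}_\ell$ acts on $W(-1)$ by $\ell^{-2}\neq1$.
\item The classes in $H^1(\Gamma_2,W^\vee)$ which vanish on $D_p$ form a space of dimension at most $1$. Indeed, those unramified at $\ell$ form a subspace of codimension at most $1$. For large $p$ we have $H^1(\qq_2,W^\vee)=H^1(\qq_q,W^\vee)=0$. So this subspace consists of classes in $H^1(\Gamma_1,W^\vee)$ which are locally trivial at $2,q,p,\infty$. By Poitou--Tate duality, it is dual to a subspace of $H^2(\Gamma_1,W_{2k})=0$.
\end{itemize}

The ring $\TT$ is local, finite and flat over $\zz_p$, with residue field $\ff_p$. Choose an element of $D_p$ on which $\overline\chi_{\mathrm{I}}\neq\overline\chi_{\mathrm{II}}$. Write $\prod_{\bbf}\rho_{\bbf}=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in an eigenbasis of this element, ordered so that $c=0$ on $D_p$. Let $\mathfrak{B}$ and $\mathfrak{C}$ be the $\TT$-modules generated by the values of $b$ and $c$. We recall the following facts from \cite[\S\S1.4--1.5]{BC}. These modules are finitely generated, and $\mathfrak{B}\mathfrak{C}$ is a proper ideal of $\TT$. The functions $a$ and $d$ take values in $\TT$ and are characters modulo $\mathfrak{B}\mathfrak{C}$. The functions $b$ and $c$ define injections
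\[
\mathrm{Hom}_{\TT}(\mathfrak{B},\ff_p)\hookrightarrow H^1(\Gamma_2,W),\qquad\mathrm{Hom}_{\TT}(\mathfrak{C},\ff_p)\hookrightarrow H^1(\Gamma_2,W^\vee).
\]
By the two bounds and Nakayama's lemma, $\mathfrak{B}$ and $\mathfrak{C}$ are cyclic. Thus $\mathfrak{B}\mathfrak{C}$ is principal.

Modulo $\mathfrak{B}\mathfrak{C}$, the character $d\chi_{\mathrm{II}}^{-1}$ has pro-$p$ image and is unramified outside $2q\ell$. None of these primes is $1$ modulo $p$, so the character is trivial. As the determinant is $\nu^{2k-1}$, we get $a+d\equiv\chi_{\mathrm{I}}+\chi_{\mathrm{II}}$. In particular, $\TT/\mathfrak{B}\mathfrak{C}$ is a quotient of $\zz_p$. At a Frobenius element at $\ell$ we have $a+d=-\ell^k-\ell^{k-1}$, so
\[
(\omega(\ell)+\ell^k)(1+\omega(\ell)^{-1}\ell^{k-1})\in\mathfrak{B}\mathfrak{C}.
\]
By (\ref{eq:adm}), this number is $p$ times a unit. Hence the maximal ideal of $\TT$ is the principal ideal $\mathfrak{B}\mathfrak{C}$.
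\end{proof}

Next we adapt Theorem \ref{thm:IY} to the family $\mu$ of Lemma \ref{lem:local}. At $\ell$, the local component of the lift is a quotient of $I_d(\mu_\ell)$ instead of a subrepresentation. Put $\lambda(x)=\prod_v\lambda_v(x)$ for $x\in\qq_{>0}$. Then $\lambda(x)\equiv1\bmod\fm$, by the product formula for $\omega$.

\begin{lem}\label{lem:quot}
Let $\bbf\in\mathcal{F}$. There is a function $C\neq0$ on $\qq_{>0}$ such that, for both $d=1$ and $d=2r$,
\[
i_d(\otimes_v\phi_v)=\sum_{B>0}C(\det B)\prod_{v\mid2q\ell}J_B(\phi_v)\prod_{v\nmid2q\ell}\frac{b_d(\mu_v)J_B(\phi_v)}{L(1/2,\mu_v\chi^B_v)}\;e(\tr BZ)
\]
is an equivariant map of $\otimes_vI_d(\mu_v)$ onto the space of forms in Theorem \ref{thm:IY}. Moreover,
\begin{equation}\label{eq:hom}
C(tx^2)=x^{2k-1}\lambda(x)^{-1}C(t)\qquad(t,x\in\qq_{>0}).
\end{equation}
\end{lem}

\begin{proof}
We have $\prod_v\mu_v(-1)=\omega_q(-1)=(-1)^\kappa$. So Theorem \ref{thm:IY} applies, with $\mu_\ell^{-1}$ in place of $\mu_\ell$. Let $\eta$ be the unramified character of $\qq_\ell^\times$ with $\eta(\ell)=Y$. Rescale the intertwining operator $\bM(Y):I_d(\eta)\to I_d(\eta^{-1})$ so that it is regular and nonzero at $Y_0=-\ell^{1/2}$. The image of $\bM(Y_0)$ is $A_d(\mu_\ell^{-1})$. Indeed, this representation is the unique irreducible quotient of the source and the unique irreducible subrepresentation of the target, and it occurs with multiplicity one (\cite{KR}, \cite{Wa}).

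The functional $J_B\circ\bM(Y)$ is a multiple of $J_B$. Evaluating on $\phi^\circ$ for generic $Y$ and using the functional equation of $\fF_\ell$, we obtain
\[
\frac{b_d(\eta^{-1})}{L(1/2,\eta^{-1}\chi^B_\ell)}\,J_B\circ\bM(Y)=\gamma_d(Y)\,Y^{-2f_\ell(B)}\bigl(1-\chi^B(\ell)Y\ell^{-1/2}\bigr)J_B,
\]
where $\gamma_d(Y)$ is independent of $B$. This holds first for $\ell$-integral $B$, and then for all $B$ by scaling. At $Y_0$, the left hand side is regular for all $B$ and nonzero for some $B$. Hence $\gamma_d(Y_0)$ is finite and nonzero. The remaining factor is the same function of $\det B$ for both values of $d$. We compose the embedding of Theorem \ref{thm:IY} with $\bM(Y_0)$, and absorb this factor and $\prod_{v\mid2q}L(1/2,\mu_v\chi_v^B)^{-1}$ into $c$. Up to a constant depending on $d$, the result is $i_d$.

The relation (\ref{eq:hom}) expresses the equivariance of $i_1$ under $\mathrm{diag}(x,x^{-1})$.
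\end{proof}

Define $\phi^1(\mu)\in\otimes_vI_1(\mu_v)$ to be spherical at $v\nmid2q\ell$. At $v\mid2q\ell$, let it be supported over $P(\qq_v)wn(\zz_v)$ and equal to $1$ on $wn(\zz_v)$. Then
\[
\bh_{\bbf}:=i_1(\phi^1(\mu))=\sum_{n\geq1}C(n)\prod_{v\nmid2q\ell}\fF_v(n,\mu_v(v))\,e(nz).
\]
Its coefficient at a squarefree $n$ is $C(n)$. In particular, $\bh_{\bbf}\neq0$ by (\ref{eq:hom}).

\begin{lem}\label{lem:half}
The set $\mathcal{F}$ is not empty. For $\bbf\in\mathcal{F}$, the function $C$ can be rescaled so that $C(n)\equiv C^0_{2q\ell}(n)\bmod\fm$ for all squarefree $n\geq1$.
\end{lem}

\begin{proof}
Let $\bh^0$ be the series obtained from $\bh_{\bbf}$ by replacing $(C,\mu)$ with $(C^0_{2q\ell},\mu^0)$. It is integral, as in Lemma \ref{lem:eis} (1). Its first coefficient is a fixed nonzero algebraic number times $1-\omega(\ell)\ell^{-k}\equiv2$, so $\bh^0\not\equiv0$. Comparing Fourier coefficients, we have
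\[
\bh^0=u\,\bpi^{-2k}L^{(2q)}(2k,\omega^2)\,(1-\omega(\ell)^2\ell^{-2k})\,E(\phi^1(\mu^0)).
\]
Here $E(\phi^1(\mu^0))$ is the Eisenstein series of weight $k+1/2$, and $u$ is a fixed algebraic number up to a root of unity. The constant terms of this Eisenstein series at the cusps are values of $\phi^1(\mu^0)$ over $\sll_2(\widehat{\zz})$, so they are zero or roots of unity. By (\ref{eq:adm}), all constant terms of $\bh^0$ lie in $\fm$.

The form $\bh^0$ is modular for $\Gamma_0(M_0)$ with some character, where $4\mid M_0$ and the prime factors of $M_0$ are $2,q,\ell$. Let $\cS'$ be the space of cusp forms of the same weight, level and character. It contains $\bh_{\bbf}$ for each $\bbf\in\mathcal{F}$, because $\mu_v$ and $\mu_v^0$ agree on units.

We claim that $\bh^0$ is congruent to an integral form in $\cS'$. Let $\mathcal{X}$ be the modular curve of full level $M_0$ over $\zz_p[\zeta_{M_0}]$, with Hodge bundle $\mathcal{L}$ and cuspidal divisor $D_\infty$. Put $\theta=\sum_{n\in\zz}e(n^2z)$. The divisor of $\theta^2$ is $2D$, where $D$ is an integral divisor supported at the cusps. Multiplication by $\theta$ identifies the integral forms of weight $k+1/2$ with the sections of $\mathcal{L}^{k+1}(-D)$. Since $\deg D=\frac12\deg\mathcal{L}$, $\Omega^1_{\mathcal{X}}\simeq\mathcal{L}^2(-D_\infty)$ and $k\geq2$, we have
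\[
H^1(\mathcal{X},\mathcal{L}^{k+1}(-D-D_\infty))=0.
\]
So the constant terms of $\bh^0$ can be removed by subtracting a form congruent to zero. Averaging over $\Gamma_0(M_0)/\Gamma(M_0)$, whose order is prime to $p$, proves the claim.

The operators $T(v^2)$ for $v\nmid2q\ell p$ and $U(v^2)$ for $v\mid2q\ell$ commute and preserve integrality \cite{Sh1}. The form $\bh^0$ is an eigenform of all of them, and $U(v^2)\bh^0=v^{2k-1}\bh^0$. Let $\Lambda$ be the localization of the $\zz_p[\zeta_{M_0}]$-lattice in $\cS'$ at this system of eigenvalues modulo $\fm$. By the claim, $\Lambda\neq0$. The Shimura correspondence then shows that $\mathcal{F}\neq\emptyset$, and that the $T(v^2)$, normalized by roots of unity, act on $\Lambda$ through $\TT$.

By Lemma \ref{lem:dvr}, $\TT=\zz_p[X]/(\mathcal{E}(X))$ for an Eisenstein polynomial $\mathcal{E}$, and $\Lambda$ is free over the discrete valuation ring $\TT\otimes\zz_p[\zeta_{M_0}]$. Let $X_{\bbf}$ be the root of $\mathcal{E}$ belonging to $\bbf$. The eigenvector $\mathcal{E}(X)/(X-X_{\bbf})\in\TT\otimes\cO$ reduces to a generator of the socle of $\TT\otimes\overline{\ff}_p$. The reduction of $\bh^0$ is killed by the maximal ideal of $\TT$. Hence $\bh^0\equiv\bh$ for some $\bh\in\Lambda\otimes\cO$ on which $\TT$ acts through $\bbf$.

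It remains to show that $\bh$ is a multiple of $\bh_{\bbf}$. By (\ref{eq:hom}), $\bh_{\bbf}$ lies in the $\bbf$-eigenspace of $\Lambda\otimes\overline{\qq}_p$, so it suffices to show that this space is a line. By Waldspurger's theorem \cite{Wa}, the representations contributing to it occur with multiplicity one, and their components at $v\neq\ell$ are $I_1(\mu_v)$. At $\ell$, the component is $A_1(\mu_\ell^{-1})$ or supercuspidal. For $v\mid2q\ell$, a vector which dies in the Jacquet module is killed by a power of $U(v^2)$. Since $U(v^2)$ is invertible on $\Lambda$, the relevant local vectors inject into the Jacquet module. We consider the three primes in turn.
\begin{itemize}
\item At $\ell$, the supercuspidal case is excluded, and the Jacquet module of $A_1(\mu_\ell^{-1})$ is a line.
\item At $q$, the two exponents differ on units by $\omega_q^2\neq1$. The character of $\Gamma_0(M_0)$ selects one of them.
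\item At $2$, the two exponents give eigenvalues of $U(4)$ with ratio $\mu_2(2)^2\not\equiv1\bmod\fm$. The localization selects one of them.
\end{itemize}
Thus the eigenspace is a line.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cong}]
Take $\bbf\in\mathcal{F}$, and normalize $C$ as in Lemma \ref{lem:half}. By Lemma \ref{lem:quot}, a multiple $\bF_M$ of $i_{2r}(\phi_M(\mu))$ has the Fourier coefficients
\[
C(n)\prod_{v\mid M,\ v\nmid2q\ell}\bigl(1-\lambda_v(v)\chi^B(v)v^{-k}\bigr)\cdot\lambda(x)^{-1}x_M^{2k-1}\,e(\tr Bb_0)\prod_{v\nmid M}G_{v,B}(\lambda_v(v)),
\]
with $B$, $n$ and $x$ as in (\ref{eq:coef}). Every factor is integral. We have $C(n)\equiv C^0_{2q\ell}(n)$, $\lambda(x)\equiv1$, and $\lambda_v(v)\equiv\omega(v)$ for all $v\neq q$, including $v=p$. Hence this coefficient is congruent to $a_M(B)$.
\end{proof}

\subsection{Choice of the primes}\label{sub:primes}

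We must find $\ell$ and $p$ which satisfy (\ref{eq:adm}) and avoid the exceptional sets of Propositions \ref{prop:height} and \ref{prop:euler}. One character $\omega$ need not supply enough primes $p$ to avoid $\mathcal{B}_\ell$. We therefore use several characters, exploiting the fact that $\mathcal{B}_\ell$ and $C_1$ do not depend on $\omega$.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Put $\delta=\varepsilon/4$ and $\beta=\varepsilon/24$, and fix an integer $J>2C_1/(\delta\beta)$. Choose distinct primes $t_1,\dots,t_J>2r$ and a prime $q$ such that $q\equiv3\bmod4$ and $q\equiv1\bmod t_1\cdots t_J$. Let $\omega_j$ be the product of a character modulo $q$ of order $t_j$ and the $\kappa$-th power of the Legendre symbol. Each $\omega_j$ satisfies our assumptions on $\omega$. Fix a primitive root $g_0$ modulo $q$ with $g_0\equiv1\bmod4$. Let $n_j\in\{t_j,2t_j\}$ be the order of $-\omega_j(g_0)$, and put $e_j=kn_j$. The $e_j$ are distinct and larger than $2r$. All these data are independent of $N$.

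Put
\[
X=(\log N)^{2+\varepsilon/2},\qquad Y=X^{1/2-2\beta},\qquad Z=X^{1/2-\beta}.
\]
Then $Y\geq(\log N)^{1+\varepsilon/24}$. Let $\mathcal{P}$ be the set of primes $\ell\in(X,2X]$ with $\ell\equiv g_0\bmod4q$, so that $\#\mathcal{P}\cdot\log X\asymp X$.

Consider the triples $(j,\ell,p)$ such that $\ell\in\mathcal{P}$, $p\in(Y,Z]$ is a prime, and $\ell$ has order exactly $e_j$ modulo $p$. Give such a triple the weight $\log p$. For $p\equiv1\bmod e_j$, there are $\#(\zz/e_j\zz)^\times$ classes of order $e_j$. By the Bombieri--Vinogradov theorem and Mertens' theorem in progressions, the total weight is
\[
(1+o(1))\,\#\mathcal{P}\sum_{j=1}^J\#(\zz/e_j\zz)^\times\sum_{\substack{Y<p\leq Z\\p\equiv1\bmod e_j}}\frac{\log p}{p-1}=(1+o(1))\,J\beta\,\#\mathcal{P}\log X.
\]
We discard the following triples.
\begin{itemize}
\item Those with $p^2\mid\ell^{e_j}-1$. Their weight is $\ll\sum_{Y<p\leq Z}(X/p^2+1)\log p=o(X)$.
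\item Those with $\ell\mid N$. Their weight is $\ll\log N\log X=o(X)$.
\item Those with $p$ in the exceptional set of Proposition \ref{prop:height} for $\omega_j$. Their weight is $\ll\log N\cdot(X/Y)\log X=o(X)$.
\item The remaining ones with $p\in\mathcal{B}_\ell$. Since $(\ell,p)$ determines $j$, their weight is at most $C_1\delta^{-1}\#\mathcal{P}\log(2X)$.
\end{itemize}
By the choice of $J$, some triple $(j,\ell,p)$ survives when $N$ is large. Put $\omega=\omega_j$. Note that $p>Y$ is large and that $\ell q^2\leq(\log N)^{2+\varepsilon}$.

The prime $p$ splits completely in $\qq(\omega)=\qq(\zeta_{t_j})$, and $\ell^k$ has order $n_j$ modulo $p$. So there is a prime $\fp\mid p$ dividing $\omega(\ell)+\ell^k$. It divides this number exactly once, because $p^2\nmid\ell^{e_j}-1$. Choose $\cc\simeq\overline{\qq}_p$ as in Proposition \ref{prop:height}. Then (\ref{eq:adm}) holds. Since $e_j>2r$, we have $p\nmid\#G(\ff_\ell)$, and so $\pr_N$ preserves the lattice in $\cM(2qN\ell)$.

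Let $\bbf$ and $\bF_{2qN\ell}$ be as in Proposition \ref{prop:cong}, and let $\bF$ be the average of $\bF_{2qN\ell}$ over $\iota(K(N)\times1)$. This is an Ikeda lift of $\bbf$, and $\bF|\in\cS(N)\otimes\cS(N)$ by (\ref{eq:block}). We have $\omega(\ell)\ell^{-k}\equiv-1$. Hence Proposition \ref{prop:cong} and Lemma \ref{lem:eis} (3) give
\[
\bF|\equiv(\pr_N\otimes1)\bE_{2qN\ell}|\equiv u\,(P_\ell(-1)\otimes1)\cK_N\mod\fm
\]
with $u\in\cO^\times$. By Propositions \ref{prop:height} and \ref{prop:euler}, we obtain
\[
\rank\bF|\geq\rank(\bF|\bmod\fm)\geq(1-\delta)d(N)-3\delta d(N)=(1-\varepsilon)d(N).\qedhere
\]
\end{proof}

\end{document}
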